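\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{mathtools}
\usepackage{enumitem}

\calclayout

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\esslim}{ess\,lim}

\def\pa{\partial}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\Hj{\mathcal{H}^1}
\def\FF{\mathcal{F}}
\def\one{\mathbf{1}}

\begin{document}
\title[Strong traces to hyperbolic systems]{Strong traces to hyperbolic systems without non-degeneracy conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
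We consider strictly hyperbolic systems of conservation laws in one space dimension which have a coordinate system of Riemann invariants, i.e.~$2\times2$ systems and rich systems of any size. We prove that every bounded quasi-solution has a strong trace at $t=0$, and that all its normal entropy fluxes have strong traces on every Lipschitz curve. Neither genuine nonlinearity nor any weaker non-degeneracy condition is assumed. The solution itself can fail to have a trace only by oscillating among states joined by a contact discontinuity which moves with the curve. We also show that initial traces need not exist for a $3\times3$ system without a coordinate system of Riemann invariants. Instead of strong precompactness of blow-up sequences, the proof uses a Sard-type property of planar vector fields with disjoint supports.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the system of $n$ conservation laws
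\begin{equation}\label{sys}
\pa_t u+\pa_x F(u)=0\,,
\end{equation}
where $F$ is smooth. We assume that it is strictly hyperbolic and that its Riemann invariants $w=(w_1,\dots,w_n)$ form a coordinate system. Writing $\pa_i=\pa/\pa w_i$, this means the following.
\begin{itemize}
\item[(R)] The states are parametrised by a smooth embedding $w\mapsto u(w)$ of a box $W=\prod_{i=1}^n[a_i,b_i]$ into $\R^n$, and on $W$ we have
$$
DF(u(w))\,\pa_i u(w)=\lambda_i(w)\,\pa_i u(w)\,,\qquad \lambda_1(w)<\dots<\lambda_n(w)\,.
$$
\end{itemize}
Such systems are called rich or semi-Hamiltonian \cite{SerreBook,Tsarev}. Every strictly hyperbolic $2\times2$ system is locally of this kind. The box need not be small, and the ranges of different $\lambda_i$ may overlap. From now on we identify a state with its coordinates $w$.

The $i$-th field is genuinely nonlinear if $\pa_i\lambda_i$ never vanishes. Many models are degenerate in the sense that this fails:
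\begin{itemize}
\item $\pa_i\lambda_i$ changes sign in elastodynamics with a non-convex stress and in the dynamics of real gases, and it vanishes on an open set if the stress has an affine piece;
\item $\pa_i\lambda_i$ vanishes identically for one field of the Aw--Rascle traffic model and for both fields of the Chaplygin gas.
\end{itemize}
Examples with arbitrary $n$ come from chromatography and electrophoresis (see \cite[Chapters 12--13]{SerreBook}).

An \emph{entropy pair} is a function $P=(\eta,q)\in C^\infty(W;\R^2)$ such that
\begin{equation}\label{pair}
\pa_i q=\lambda_i\,\pa_i\eta\,,\qquad i=1,\dots,n\,.
\end{equation}
We work with the counterpart for systems of Panov's quasi-solutions \cite{Pan07,EM}.

\begin{definition}\label{def:quasi}
Let $\Omega\subseteq\R^2$ be open. A measurable function $w:\Omega\to W$ is a \emph{quasi-solution} to \eqref{sys} if, for every entropy pair $P=(\eta,q)$, the distribution
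\begin{equation}\label{prod}
\mu_P:=\pa_t\eta(w)+\pa_x q(w)
\end{equation}
is a Radon measure on $\Omega$ whose total variation $|\mu_P|$ is finite on bounded subsets of $\Omega$.
\end{definition}

\begin{remark}\label{rem:entropy}
Suppose that there is an entropy $\eta_0$ with positive definite Hessian with respect to $u$, and that $\Omega$ has Lipschitz boundary. Then every entropy solution (i.e.~$\mu_P\le0$ whenever $\eta$ has non-negative Hessian) is a quasi-solution. Indeed, any entropy is the difference of the convex entropies $\eta+C\eta_0$ and $C\eta_0$. For a convex one, testing \eqref{prod} with $\ph\min\{1,\dist(\cdot,\pa\Omega)/\eps\}$, where $0\le\ph\in C_c^1(\R^2)$, bounds the measure up to the boundary. The same applies in the presence of a bounded source term. Weak solutions whose entropy productions are measures are also known as finite entropy solutions \cite{Tal2}.
\end{remark}

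\begin{definition}\label{def:trace}
A bounded function $g$ on $(0,T)\times\R$ has the \emph{strong trace} $g_0$ at $t=0$ if $\esslim_{t\to0^+}g(t,\cdot)=g_0$ in $L^1_{loc}(\R)$. It has the strong trace $g_\gamma$ on the right side of a curve $x=\gamma(t)$ if
$$
\esslim_{y\to0^+}\int_0^T\bigl|g(t,\gamma(t)+y)-g_\gamma(t)\bigr|\,dt=0\,.
$$
\end{definition}

Strong traces give a meaning to nonlinear boundary and interface conditions, and they exclude initial layers. They are automatic for $BV$ solutions, but the solutions constructed by compensated compactness \cite{DiPerna,Serre86} come with no $BV$ bound.

For scalar equations the theory went through two stages. Traces were first obtained under non-degeneracy conditions, by Chen and Rascle \cite{CR} and by Vasseur \cite{Vas01}, whose blow-up method became the standard tool. These conditions were then removed by Panov \cite{Pan05,Pan07} and by Kwon and Vasseur \cite{KV}. Erceg and Mitrovi\'c \cite{EM} carried out the second stage for initial traces of anisotropic degenerate parabolic equations, and \cite{EKKM} does so for stochastic conservation laws.

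For systems, only the first stage has been reached. Isentropic gas dynamics with adiabatic exponent $3$, vacuum included, was treated by Vasseur \cite{Vas99} and Golding \cite{Golding}. The closest results to ours are due to Talamini, and concern $2\times2$ systems on a box of Riemann invariants with \emph{both fields genuinely nonlinear}. He proved strong continuity in time \cite{Tal1} and existence of traces on Lipschitz curves as limits of averages over half-balls \cite{Tal2}. Traces on curves in the sense of Definition \ref{def:trace} are obtained in \cite{Tal2} under the further condition $\sup\lambda_1<\inf\lambda_2$.

The scalar route to the second stage is closed for systems. In \cite{Pan07,EM} the solution is truncated to an interval of states on which the equation either has compact blow-up sequences or loses an independent variable. For systems such a truncation is not available. Moreover, the values of $w_i$ at which the $i$-th field degenerates depend on the other invariants, which are merely measurable functions of $(t,x)$. Our argument does not distinguish degenerate states from non-degenerate ones, and it gives the following theorem.

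\begin{theorem}\label{main-initial}
Assume (R). Then every quasi-solution to \eqref{sys} in $(0,T)\times\R$ has a strong trace at $t=0$.
\end{theorem}

On a moving curve there is an obstruction, which we now describe.

\begin{definition}\label{def:class}
Let $v\in W$ and $s\in\R$. If $s=\lambda_i(v)$ for some (necessarily unique) $i$, the \emph{contact class} $[v]_s$ is the largest segment in $W$ through $v$, parallel to the $i$-th axis, on which $\lambda_i=s$. It may reduce to a point. For all other $s$ we put $[v]_s=\{v\}$.
\end{definition}

By \eqref{pair}, every function $q-s\eta$ is constant on $[v]_s$. Hence any measurable function of $x-st$ with values in $[v]_s$ solves \eqref{sys} with $\mu_P=0$ for all $P$. Unless $[v]_s$ is a point, such a solution need not have a trace on the line $x=st$. Our main result says that nothing else can go wrong.

\begin{theorem}\label{main-curves}
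Assume (R). Let $\gamma:[0,T]\to\R$ be Lipschitz and let $w$ be a quasi-solution to \eqref{sys} in $\{0<t<T,\ \gamma(t)<x<\gamma(t)+1\}$. Then there is a measurable function $w_\gamma:(0,T)\to W$ such that
\begin{equation}\label{trace-curve}
\esslim_{y\to0^+}\int_0^T\dist\Bigl(w(t,\gamma(t)+y),\,[w_\gamma(t)]_{\dot\gamma(t)}\Bigr)\,dt=0\,.
\end{equation}
In particular, for every entropy pair the normal flux $q(w)-\dot\gamma\eta(w)$ has the strong trace $q(w_\gamma)-\dot\gamma\eta(w_\gamma)$. This includes the components of $F(u)-\dot\gamma u$.
\end{theorem}

\begin{corollary}\label{cor}
Assume (R), and let a weak solution $u$ to \eqref{sys} in $(0,\infty)\times\R$ be a quasi-solution.
\begin{enumerate}[label=(\roman*)]
\item After a modification on a null set, $u\in C([0,\infty);L^1_{loc}(\R))$. Initial data which are attained weakly are therefore attained strongly.
\item If no $\lambda_i$ is constant on a non-trivial segment parallel to the $i$-th axis, then $u$ has strong traces on both sides of every Lipschitz curve $x=\gamma(t)$.
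\end{enumerate}
\end{corollary}

Part (ii) covers elastodynamics with any smooth stress which has positive derivative and is not affine on an interval. It is new even for genuinely nonlinear $2\times2$ systems, since it removes the condition $\sup\lambda_1<\inf\lambda_2$.

Strict hyperbolicity alone is not enough for these results.

\begin{theorem}\label{counter}
The strictly hyperbolic system
\begin{equation}\label{3x3}
\pa_tu_1+\pa_xu_1=0\,,\qquad \pa_tu_2-\pa_xu_2=0\,,\qquad \pa_tu_3+\pa_x(u_1u_2)=0
\end{equation}
has a bounded continuous weak solution in $(0,\infty)\times\R$ which conserves all $C^1$ entropies and has no strong trace at $t=0$.
\end{theorem}

The proof of Theorems \ref{main-initial} and \ref{main-curves} has the following steps.
\begin{enumerate}[label=(\alph*)]
\item For each $i$ and $\xi$ we construct two non-negative entropies, supported in $\{w_i\ge\xi\}$ and $\{w_i\le\xi\}$, which travel with a speed close to $\lambda_i$ (Lemma \ref{lm:positive}).
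\item We show that if two non-negative densities have disjoint supports and the first one crosses the boundary, then the second one vanishes there (Lemma \ref{lm:separation}). This replaces precompactness.
\item It follows that if $w_i$ has no limit in the mean at a boundary point, then a strictly positive entropy of the $i$-th family has zero normal flux there. Two such families would produce a non-constant quasiregular map which is constant on a half-plane. So there is at most one, and it moves in a contact class (Theorem \ref{averaged}). This already gives Theorem \ref{main-initial}.
\item We pass from averages to individual curves $x=\gamma(t)+y$ by a stopping time argument (Lemma \ref{lm:line}).
\end{enumerate}

Several ingredients have earlier sources. The entropies in (a) combine the exponential entropies of Lax \cite{Lax} with the one-sided entropies of Serre \cite{Serre86} (see also \cite{PT}). The observation that curves carrying disjoint ranges of values cannot cross was used by Marconi \cite{Marconi}. Sard-type properties of planar Lipschitz potentials are central in \cite{ABC}, and level sets of such potentials are used for systems in \cite{Tal2}.

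Section 2 contains the entropies and the weak traces. Steps (b)--(c) are carried out in Section 3 and step (d) in Section 4. Theorem \ref{counter} is proved in Section 5, and Section 6 comments on the scope of the results.

\section{Entropies and weak traces}

Eliminating $q$ from \eqref{pair}, we see that $\eta$ is an entropy if and only if
\begin{equation}\label{darboux}
\pa_i\pa_j\eta=\Gamma_{ij}\,\pa_i\eta+\Gamma_{ji}\,\pa_j\eta\quad(i\ne j)\,,\qquad
\Gamma_{ij}:=\frac{\pa_j\lambda_i}{\lambda_j-\lambda_i}\,.
\end{equation}
The components of $u(w)$ are $n$ solutions with independent gradients. Hence the integrability conditions of \eqref{darboux} hold, and in particular
\begin{equation}\label{semiH}
\pa_k\Gamma_{ij}=\pa_j\Gamma_{ik}\qquad\text{for distinct }i,j,k\,.
\end{equation}
We use the classical theorem of Darboux (see \cite{Tsarev} and \cite[Chapter 12]{SerreBook}): \emph{given smooth functions on the $n$ coordinate lines through a point of $W$ which agree at that point, the linear system \eqref{darboux} has exactly one smooth solution on $W$ with these values.} For $n=2$ this is the Goursat problem.

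\begin{lemma}\label{lm:onesided}
Let $L$ be a line parallel to the $i$-th axis which meets $W$. There are a smooth function $h>0$ on $W$ and a constant $C$ with the following property. For every $g\in C^\infty([a_i,b_i])$ with $g(a_i)=0$ there is an entropy pair such that $\eta=g(w_i)$ on $L\cap W$ and
\begin{equation}\label{volterra}
|\eta(w)-h(w)g(w_i)|+|q(w)-\lambda_i(w)\eta(w)|\le C\int_{a_i}^{w_i}|g(\zeta)|\,d\zeta\,,\qquad w\in W\,.
\end{equation}
In particular, if $g=0$ on $[a_i,\xi]$, then $\eta=q=0$ on $\{w_i\le\xi\}$. The same holds with the roles of $a_i$ and $b_i$ exchanged.
\end{lemma}

\begin{proof}
Apply Darboux's theorem at the point where $L$ meets the face $\{w_i=a_i\}$, with the value $g$ on $L$ and zero on the other coordinate lines. By uniqueness for the equations \eqref{darboux} which do not involve the index $i$, the solution $\eta$ vanishes on this face. Then $q$ is constant on the face, and we take this constant to be zero.

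By \eqref{semiH} there is $h>0$ such that $\pa_jh=\Gamma_{ij}h$ for $j\ne i$ and $h=1$ on $L$. Put
$$
e_j:=h\,\pa_j(\eta/h)=\pa_j\eta-\Gamma_{ij}\eta\,,\qquad j\ne i\,.
$$
From \eqref{darboux} and \eqref{pair},
$$
\pa_ie_j=\Gamma_{ji}e_j+(\Gamma_{ji}\Gamma_{ij}-\pa_i\Gamma_{ij})\eta\,,\qquad
\pa_i(q-\lambda_i\eta)=-(\pa_i\lambda_i)\eta\,.
$$
The functions $e_j$ and $q-\lambda_i\eta$ vanish on the face. With $m(\zeta):=\max_{w_i=\zeta}|\eta|$, they are therefore bounded by $C\int_{a_i}^{w_i}m$. Integrating $e_j/h$ in a slice $w_i=\mathrm{const}$, starting from $L$, we get the same bound for $\eta-hg$. Thus $m(\zeta)\le C|g(\zeta)|+C\int_{a_i}^\zeta m$. Gronwall's inequality gives $\int_{a_i}^\zeta m\le C\int_{a_i}^\zeta|g|$, and \eqref{volterra} follows.
\end{proof}

\begin{lemma}\label{lm:positive}
For every $\vartheta>0$ there is $M=M(\vartheta)$ such that for all $i$, $\xi\in(a_i,b_i)$ and $\eps>0$ there are entropy pairs $P^\pm_{i,\xi,\eps}=(\eta^\pm,q^\pm)$ satisfying
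\begin{gather*}
0\le\eta^\pm\le M\quad\text{and}\quad|q^\pm-\lambda_i\eta^\pm|\le\vartheta\eta^\pm\quad\text{on }W\,,\\
\eta^\pm=0\ \text{ if }\pm(w_i-\xi)\le0\,,\qquad \eta^\pm\ge1\ \text{ if }\pm(w_i-\xi)\ge\eps\,.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\omega$ be smooth and non-decreasing, with $\omega=0$ on $(-\infty,0]$ and $\omega=1$ on $[1,\infty)$. Fix a line $L$ and apply Lemma \ref{lm:onesided} to
$$
g(\zeta)=\frac{2}{\min h}\,\omega\Bigl(\frac{\zeta-\xi}{\eps}\Bigr)e^{k(\zeta-\xi)}\,.
$$
Since $\omega$ is monotone, the right-hand side of \eqref{volterra} is at most $Cg(w_i)/k$. A large $k$, depending on $\vartheta$ but not on $\xi$ or $\eps$, gives $P^+_{i,\xi,\eps}$. The other sign is symmetric.
\end{proof}

To keep track of null sets, we fix a countable family $\FF$ of entropy pairs, closed under rational linear combinations, which contains
\begin{itemize}
\item the pairs of Lemma \ref{lm:positive} with rational $\vartheta,\xi,\eps$;
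\item a uniformly dense subset of the space of all entropy pairs;
\item for each $i$, each rational $\xi$ and each sign, a uniformly dense subset of the space of pairs vanishing on $\{\pm(w_i-\xi)\le0\}$.
\end{itemize}

We write $z=(t,x)$, $\Div=\Div_{t,x}$, and $D_r(z)$ for the disc with centre $z$ and radius $r$. Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with \emph{inner} unit normal $N=(N_t,N_x)$. Let $B\in L^\infty(\Omega;\R^2)$ be a field whose divergence in $\Omega$ is a finite measure $\mu$. We always extend such a field by zero. By \cite{Anz,CF} it has a weak normal trace $\Tr B\in L^\infty(\pa\Omega)$, characterised by
\begin{equation}\label{normal-trace}
\Div B=\mu+(\Tr B)\,\Hj|_{\pa\Omega}\qquad\text{in }\R^2\,.
\end{equation}
For a quasi-solution $w$ in $\Omega$ this applies to the fields $B_P:=P(w)$.

For $z\in\pa\Omega$ we introduce the approximate lower and upper limits
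\begin{align*}
\alpha_i(z)&:=\sup\bigl\{\xi:\ |\{w_i<\xi\}\cap\Omega\cap D_r(z)|=o(r^2)\bigr\}\,,\\
\beta_i(z)&:=\inf\bigl\{\xi:\ |\{w_i>\xi\}\cap\Omega\cap D_r(z)|=o(r^2)\bigr\}\,.
\end{align*}
They are Borel functions of $z$, and the box $S_z:=\prod_i[\alpha_i(z),\beta_i(z)]\subseteq W$ satisfies
\begin{equation}\label{mean}
\lim_{r\to0}\frac1{r^2}\int_{\Omega\cap D_r(z)}\dist(w,S_z)\,dt\,dx=0\,.
\end{equation}

\begin{lemma}\label{lm:weak}
For $\Hj$-a.e.~$z\in\pa\Omega$ there is a probability measure $\nu_z$ on $S_z$ such that the following holds for every $P\in\FF$.
\begin{enumerate}[label=(\roman*)]
\item $|\mu_P|(\Omega\cap D_r(z))=o(r)$.
\item Every weak-$\star$ limit point $\bar B$ of $B_P(z+r\,\cdot)$, $r\to0$, vanishes outside the half-plane $\Pi=\{\zeta:\zeta\cdot N(z)>0\}$, and $\Div\bar B=\Tr B_P(z)\,\Hj|_{\pa\Pi}$ in $\R^2$.
\item $\Tr B_P(z)=\int P\cdot N(z)\,d\nu_z$.
\end{enumerate}
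\end{lemma}

\begin{proof}
The measures $|\mu_P|$ and $\Hj|_{\pa\Omega}$ are mutually singular, so (i) follows by differentiation of measures. If in addition $z$ is a Lebesgue point of $N$ and of $\Tr B_P$, rescaling \eqref{normal-trace} gives (ii).

Let $\zeta_1,\zeta_2$ be the tangential and the normal coordinate, and fix $0\le\ph\in C_c^1(\R)$ with integral one. For $\kappa>0$ consider the images of the measure $\kappa^{-1}\ph(\zeta_1)\one_{\{0<\zeta_2<\kappa\}}d\zeta$, restricted to the rescaled domain, under $w(z+r\,\cdot)$. By \eqref{mean}, along a sequence $r\to0$ they converge to a probability measure $\nu^\kappa$ on $S_z$. Testing (ii) with $\ph(\zeta_1)(1-|\zeta_2|/\kappa)_+$ we find
$$
\Bigl|\Tr B_P(z)-\int P\cdot N(z)\,d\nu^\kappa\Bigr|\le C\kappa\|P\|_\infty\,.
$$
Any limit point of $\nu^\kappa$, $\kappa\to0$, satisfies (iii).
\end{proof}

Finally, put $(\eta,q)\wedge(\eta',q'):=\eta q'-q\eta'$. We need the following case of the div--curl lemma of Murat and Tartar (see \cite[Chapter 9]{SerreBook}): \emph{if $B_m\to B$ and $B'_m\to B'$ weakly-$\star$ in $L^\infty$ on an open set, and their divergences tend to zero locally in total variation, then $B_m\wedge B'_m\to B\wedge B'$ weakly-$\star$.}

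\section{Existence of traces in the mean -- proof of Theorem \ref{main-initial}}

Our aim in this section is to show that $S_z$ lies in a contact class. We use Smirnov's decomposition theorem \cite[Theorem C]{Smirnov} (see also \cite{PS,BB}) in the following form.

\begin{theorem}[Smirnov]\label{smirnov}
Let $B=(\eta,q)$ be a bounded Borel field on $\R^2$ with compact support. Assume that $|q|\le\Lambda\eta$ for some $\Lambda>0$ and that $\Div B$ is a finite measure. Then there is a finite Borel measure $\pi$ on the set of Lipschitz curves $X:[t_X^-,t_X^+]\to\R$, $t_X^-<t_X^+$, such that
\begin{equation}\label{superposition}
\int\ph\,\eta\,dt\,dx=\int\!\!\int_{t_X^-}^{t_X^+}\ph(t,X(t))\,dt\,d\pi(X)
\end{equation}
for every bounded Borel function $\ph$. Almost every curve satisfies $\dot X=(q/\eta)(t,X)$ a.e. The images of $\pi$ under $X\mapsto(t_X^-,X(t_X^-))$ and $X\mapsto(t_X^+,X(t_X^+))$ are the positive and the negative part of $\Div B$.
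\end{theorem}

The theorem is usually stated for acyclic fields. Our $B$ is acyclic: if $0\le\theta\le1$ and $\Div(\theta B)=0$, then testing with the function $t$ gives $\int\theta\eta=0$. The curves are tangent to $B$, so they are graphs over the time axis.

The next lemma is the basis of the paper. It does not refer to the system.

\begin{lemma}\label{lm:separation}
Let $\Omega$ be a bounded Lipschitz domain, and let $B_k=(\eta_k,q_k)$, $k=1,2$, be bounded fields on $\Omega$ whose divergences are finite measures. Assume that, for some $\Lambda>0$,
$$
|q_k|\le\Lambda\eta_k\qquad\text{and}\qquad\eta_1\eta_2=0\qquad\text{a.e.~in }\Omega\,.
$$
Then for $\Hj$-a.e.~$z\in\pa\Omega$ with $\Tr B_1(z)\ne0$ we have
\begin{equation}\label{vanish}
\int_{\Omega\cap D_r(z)}\eta_2\,dt\,dx=o(r^2)\,.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $B_k$ by $(\eta_k,-q_k)(-t,x)$ changes the sign of the traces. So it is enough to consider the set where $\Tr B_1>0$.

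We first extract from $B_1$ a part which has no sources near the boundary. Let $\pi_1$ be given by Theorem \ref{smirnov} for $B_1$. For rational $\tau$, let $\mathcal X_\tau$ be the set of curves which start on $\pa\Omega$ and satisfy $t_X^-<\tau<t_X^+$. Restricting $\pi_1$ to $\mathcal X_\tau$ in \eqref{superposition} defines a density $\theta\eta_1$ with $0\le\theta\le1$. By \eqref{normal-trace}, the initial points of these curves are distributed as $\varrho_\tau\Hj|_{\pa\Omega}$, where $0\le\varrho_\tau\le(\Tr B_1)_+$ and $\varrho_\tau=0$ for $t\ge\tau$. None of them ends before time $\tau$, hence
\begin{equation}\label{subfield}
\Div(\theta B_1)=\varrho_\tau\,\Hj|_{\pa\Omega}\qquad\text{in }\{t<\tau\}\,.
\end{equation}
Every curve starting on $\pa\Omega$ belongs to some $\mathcal X_\tau$. Thus the sets $\{\varrho_\tau>0\}$ cover $\{\Tr B_1>0\}$ up to a null set.

Fix $\tau$, a (rotated) open rectangle $V\subset\{t<\tau\}$ in which $\Omega$ is the region above a Lipschitz graph, and $0\le\chi\in C_c^\infty(V)$. Countably many such choices suffice, so we only need to prove \eqref{vanish} at almost every boundary point where $\varrho_\tau\chi>0$.

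By \eqref{subfield} there is a Lipschitz function $\phi$, which we extend to a Lipschitz function on $\R^2$, such that
$$
\theta B_1=(\pa_x\phi,-\pa_t\phi)\qquad\text{in }V\cap\Omega\,.
$$
By \eqref{subfield} and Green's formula, its derivative along $V\cap\pa\Omega$ has absolute value $\varrho_\tau$. Let $Z$ be the Borel set of points where $\phi$ is differentiable with zero gradient. Since $B_1=0$ where $\eta_2>0$, the set $Z$ contains almost all of $\{\chi\eta_2>0\}$.

Now let $\pi_2$ be given by Theorem \ref{smirnov} for $\chi B_2$. By \eqref{superposition}, $\pi_2$-a.e.~curve lies in $Z$ at almost all times. Hence the Lipschitz function $t\mapsto\phi(t,X(t))$ is constant. Denote its value by $p(X)$, and let $\sigma$ be the image of $\pi_2$ under $p$. It is a finite measure on $\R$.

We claim that $\sigma$ is singular. For every $t$, the set
$$
C_t:=\{\phi(t,x):(t,x)\in Z\}
$$
consists of critical values of a Lipschitz function of one variable, so it has Lebesgue measure zero. By Fubini's theorem, for a.e.~$t$ we have $(t,X(t))\in Z$, and thus $p(X)\in C_t$, for $\pi_2$-a.e.~curve defined at time $t$. Take a countable dense set of such times $t_l$. Every curve is defined at one of them, so $\sigma$ is concentrated on the null set $\bigcup_lC_{t_l}$, as claimed.

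Consequently $\sigma([p-r,p+r])=o(r)$ for all $p$ outside a Lebesgue null set. By the area formula on $V\cap\pa\Omega$, the value $\phi(z)$ lies outside this null set for $\Hj$-a.e.~$z\in V\cap\pa\Omega$ with $\varrho_\tau(z)>0$. Fix such a point. A curve which meets $D_r(z)$ spends at most the time $2r$ there, and satisfies $|p(X)-\phi(z)|\le Cr$, where $C$ is the Lipschitz constant of $\phi$. By \eqref{superposition},
$$
\int_{D_r(z)}\chi\eta_2\,dt\,dx\le2r\,\sigma\bigl([\phi(z)-Cr,\phi(z)+Cr]\bigr)=o(r^2)\,.
$$
If $\chi(z)>0$, this is \eqref{vanish}.
\end{proof}

\begin{theorem}\label{averaged}
Assume (R), and let $w$ be a quasi-solution in a bounded Lipschitz domain $\Omega$. Then for $\Hj$-a.e.~$z\in\pa\Omega$ the set $S_z$ in \eqref{mean} is either a point or, for some $i$, a segment parallel to the $i$-th axis on which
$$
N_t(z)+N_x(z)\lambda_i=0\,.
$$
\end{theorem}

\begin{proof}
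Fix a point $z$ at which Lemma \ref{lm:weak} holds, and at which Lemma \ref{lm:separation} holds for all couples of fields $B_P$, $P\in\FF$, that satisfy its assumptions. This excludes only a null set. We omit $z$ from $\alpha_i$, $\beta_i$ and $N$.
\smallskip

\noindent\textbf{I.} We claim that
\begin{equation}\label{zero-flux}
\int P\cdot N\,d\nu_z=0
\end{equation}
whenever the pair $P$ vanishes on $\{w_i\le\xi\}$ for some $\xi>\alpha_i$, or on $\{w_i\ge\xi\}$ for some $\xi<\beta_i$.

Consider the first case, the second being symmetric. If $\alpha_i=b_i$, then $P=0$. Otherwise we may decrease $\xi$ to a rational number in $(\alpha_i,b_i)$, and by density we may assume that $P\in\FF$. Choose rational $\xi'$ and $\eps>0$ with $\alpha_i<\xi'-\eps$ and $\xi'+\eps<\xi$. Let $P^\pm=P^\pm_{i,\xi',\eps}$, with $\vartheta=1$.

We have $\eta^-\ge1$ on $\{w_i\le\xi'-\eps\}$. By the definition of $\alpha_i$, the density $\eta_2=\eta^-(w)$ therefore does not satisfy \eqref{vanish}. Also $\eta^+\ge1$ wherever $P\ne0$. Hence, for a large integer $k$, both $B_{P^+}$ and $B_{P+kP^+}$ can serve as $B_1$ in Lemma \ref{lm:separation}, with $B_2=B_{P^-}$. Both must have zero trace at $z$. So $\Tr B_P(z)=0$, and Lemma \ref{lm:weak}(iii) gives \eqref{zero-flux}.
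\smallskip

\noindent\textbf{II.} Next we show that $\alpha_i<\beta_i$ for at most one index. Take a rational $\vartheta>0$ such that $\lambda_{k+1}-\lambda_k\ge3\vartheta$ on $W$ for all $k$. If $\alpha_i<\beta_i$, choose rational numbers $\alpha_i<\xi<\xi'<\beta_i$ and $0<\eps<(\xi'-\xi)/2$, and set
$$
P^i=(\eta^i,q^i):=P^+_{i,\xi,\eps}+P^-_{i,\xi',\eps}\,.
$$
Then $\eta^i\ge1$ and $|q^i-\lambda_i\eta^i|\le\vartheta\eta^i$ on all of $W$, while $\Tr B_{P^i}(z)=0$ by step I.

Suppose that this happens for two indices $i<j$. On $W$ we have
$$
P^i\wedge P^j\ge(\lambda_j-\lambda_i-2\vartheta)\eta^i\eta^j\ge\vartheta\,.
$$
Let $\bar B^i,\bar B^j$ be limits of the corresponding rescaled fields along a common sequence $r\to0$. By Lemma \ref{lm:weak}(i) and the div--curl lemma, $\bar B^i\wedge\bar B^j\ge\vartheta$ in $\Pi$. By Lemma \ref{lm:weak}(ii), both fields vanish outside $\Pi$ and are divergence free in the whole plane. Write $\bar B^k=(\pa_x\phi^k,-\pa_t\phi^k)$ and $\Phi=(\phi^i,\phi^j)$. The map $\Phi:\R^2\to\R^2$ is Lipschitz, $\det D\Phi\ge\vartheta$ in $\Pi$, and $D\Phi=0$ outside $\Pi$. Therefore
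$$
|D\Phi|^2\le K\det D\Phi\qquad\text{a.e.~in }\R^2
$$
for some constant $K$, i.e.~$\Phi$ is quasiregular. By the Stoilow factorisation \cite[Section 5.5]{AIM}, such a map is a holomorphic function composed with a homeomorphism. Since $\Phi$ is constant on a half-plane, it is constant everywhere. This contradicts $\det D\Phi\ge\vartheta$ in $\Pi$.
\smallskip

\noindent\textbf{III.} It remains to consider the case in which $S_z$ is a non-trivial segment of a line $L$ parallel to the $i$-th axis. Let $g$ be a smooth function passing from $0$ to $1$, with $g'$ compactly supported in $(\alpha_i,\beta_i)$. The two versions of Lemma \ref{lm:onesided}, applied to $g$ and to $1-g$, give two pairs for which \eqref{zero-flux} holds. Their sum $(\eta,q)$ has $\eta=1$ on $L$. By \eqref{pair}, $q$ is constant on $L$, and evaluating it at $w_i=b_i$ gives $q=\int\lambda_ig'\,dw_i$, the integral being taken along $L$. Since $\nu_z$ is a probability measure on $L$, \eqref{zero-flux} becomes
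$$
\int(N_t+N_x\lambda_i)\,g'\,dw_i=0\,.
$$
Letting $g'$ concentrate at an arbitrary point of $(\alpha_i,\beta_i)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-initial}]
Apply Theorem \ref{averaged} in $\Omega=(0,T)\times(-R,R)$. On $\{t=0\}$ we have $N=(1,0)$, so $S_{(0,x)}$ is a single point $w_0(x)$ for a.e.~$x$. By Lemma \ref{lm:weak}(iii), $\Tr B_P(0,x)=\eta(w_0(x))$ for $P\in\FF$.

Let $E$ be the set of times $t$ such that $(t,x)$ is a Lebesgue point of $w$ for a.e.~$x$. It has full measure. For $t\in E$ and $\ph\in C_c^1(-R,R)$, \eqref{normal-trace} gives
$$
\Bigl|\int\bigl(\eta(w(t,x))-\eta(w_0(x))\bigr)\ph(x)\,dx\Bigr|\le C_{\ph,P}\Bigl(t+|\mu_P|\bigl((0,t]\times(-R,R)\bigr)\Bigr)\,.
$$
Thus $\eta(w(t,\cdot))\to\eta(w_0)$ weakly-$\star$ in $L^\infty(-R,R)$ as $E\ni t\to0$. Take $P=P^+_{i,\xi,\eps}\in\FF$ and integrate over $\{w_{0,i}\le\xi\}$, where $\eta^+(w_0)=0$. We obtain
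$$
\bigl|\{x\in(-R,R):\ w_{0,i}(x)\le\xi,\ w_i(t,x)\ge\xi+\eps\}\bigr|\to0\,.
$$
The pairs $P^-_{i,\xi,\eps}$ give the symmetric statement. As $\xi$ and $\eps$ are arbitrary rationals, $w(t,\cdot)\to w_0$ in measure on $(-R,R)$. By boundedness, the convergence holds in $L^1(-R,R)$.
\end{proof}

\section{Existence of traces on Lipschitz curves -- proof of Theorem \ref{main-curves}}

Theorem \ref{averaged} still allows $w$ to be far from the contact class in very thin layers parallel to the curve. We exclude this by showing that, as long as $w$ is close to the class on average, the entropies of a non-characteristic family can cross such a layer in one direction only. This rests on the following order property.

\begin{lemma}\label{lm:order}
Let $\phi^+,\phi^-$ be Lipschitz functions of $(t,y)\in[\tau_-,\tau_+]\times\R$ such that, for some $\Lambda>0$,
$$
|\pa_t\phi^\pm|\le\Lambda\pa_y\phi^\pm\,,\qquad\nabla\phi^+\wedge\nabla\phi^-=0\qquad\text{a.e.}
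$$
Put $\phi=\phi^++\phi^-$. If $\phi(z)<\phi(z')$, then $\phi^\pm(z)\le\phi^\pm(z')$.
\end{lemma}

\begin{proof}
Let $\phi(z)<p<\phi(z')$. The function $\phi$ is non-decreasing in all directions $(t,y)$ with $y\ge\Lambda|t|$. Hence $\{\phi>p\}=\{y>X(t)\}$ for a Lipschitz function $X$. For smooth $H$ the field $H(\phi)\nabla\phi^+$ is curl free, because $\nabla\phi\wedge\nabla\phi^+=0$. Letting $H\to\one_{(p,\infty)}$ pointwise and boundedly, we get $\one_{\{y>X(t)\}}\nabla\phi^+=\nabla\Psi$ with $\Psi$ Lipschitz. Now $\Psi$ is constant below the graph of $X$, and $\Psi-\phi^+$ is constant above it. So $\phi^+$ is constant on the graph. Since $z$ lies below the graph, $z'$ lies above it, and $\phi^+$ is non-decreasing in $y$, we have $\phi^+(z)\le\phi^+(z')$. The same argument applies to $\phi^-$.
\end{proof}

\begin{lemma}\label{lm:line}
Let $S=[v]_s$ be a contact class, $d:=\dist(\cdot,S)$ and $O:=(-1,2)\times(-1,1)$. Let $s_m=s_m(t)$ be uniformly bounded, with $s_m\to s$ in $L^1(-1,2)$. Let $w^m:O\to W$ be measurable functions such that
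\begin{enumerate}[label=(\roman*)]
\item $d(w^m)\to0$ in $L^1(O)$;
\item for every $P=(\eta,q)\in\FF$, with $f_P^m:=q(w^m)-s_m\eta(w^m)$, the distributions $\mu_P^m:=\pa_t\eta(w^m)+\pa_yf_P^m$ are measures and $|\mu_P^m|(O)\to0$;
\item $(t,0)$ is a Lebesgue point of $w^m$ for a.e.~$t$.
\end{enumerate}
Then $\int_0^1d(w^m(t,0))\,dt\to0$.
\end{lemma}

\begin{proof}
The proof has four steps. We write $f_P:=q-s\eta$ and recall that this function is constant on $S$.
\smallskip

\noindent\textbf{I.} We begin with two estimates and a choice of constants. For an open interval $J\subseteq(-1,2)$, the derivative of $y\mapsto\int_Jf_P^m(t,y)\,dt$ is bounded by the measure $2\|\eta\|_\infty dy+|\mu_P^m|(J\times dy)$. By (iii), the averages of this function over $(-h,h)$ tend to $\int_Jf_P^m(t,0)\,dt$ as $h\to0$. Hence, for $0<h<1$ and $P\in\FF$,
\begin{equation}\label{line-box}
\Bigl|\int_Jf_P^m(t,0)\,dt-\frac1{2h}\int_{-h}^h\!\int_Jf_P^m\,dt\,dy\Bigr|
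\le2h\|\eta\|_\infty+|\mu_P^m|\bigl(J\times(-1,1)\bigr)\,.
\end{equation}
Letting first $m\to\infty$ and then $h\to0$, we obtain from (i) that
\begin{equation}\label{line-weak}
\lim_{m\to\infty}\ \sup_J\Bigl|\int_J\bigl(f_P^m(t,0)-f_P(v)\bigr)\,dt\Bigr|=0\,.
\end{equation}

Let $i$ be the index with $\lambda_i(v)=s$, or any index if there is none. Let $L\supseteq S$ be the line through $v$ parallel to the $i$-th axis. By strict hyperbolicity, $\lambda_j\ne s$ on $S$ for $j\ne i$. So there are signs $\varsigma_j$, a rational $c>0$ and $d_0>0$ such that $\varsigma_j(\lambda_j-s)\ge3c$ on $\{d\le d_0\}$. We use Lemma \ref{lm:positive} with $\vartheta=c$ and $M=M(c)$. For $j\ne i$ put
\begin{equation}\label{PG}
P=P^+_{j,\xi,\eps}+P^-_{j,\xi,\eps}\,,\qquad G=\{w\in W:|w_j-\xi|\le\eps\}\,.
\end{equation}
Then $0\le\eta\le M$ on $W$, and $\varsigma_jf_P\ge2c$ on $\{d\le d_0\}\setminus G$. Therefore
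\begin{equation}\label{sign}
\varsigma_jf_P\ge2c-C_0(d+\one_G)\qquad\text{on }W\,,
\end{equation}
where $C_0$ does not depend on $j$, $\xi$ or $\eps$. Fix $\delta,\kappa\in(0,1)$ with
\begin{equation}\label{small}
6C_0\delta+6M\kappa\le c/8\,,
\end{equation}
and let $E_m:=\{t\in[0,1]:d(w^m(t,0))>\delta\}$. We shall prove that
\begin{equation}\label{goal}
\limsup_{m\to\infty}|E_m|\le C_\delta\,\kappa\,,
\end{equation}
with $C_\delta$ independent of $\kappa$. Since $E_m$ does not depend on $\kappa$, this gives $|E_m|\to0$ for every small $\delta$, which is the assertion. We pass to a subsequence along which the upper limit in \eqref{goal} is a limit.
\smallskip

\noindent\textbf{II.} We now locate the scales at which $w^m$ first moves away from $S$. Let $A_m(t,r)$ be the average of $d(w^m)$ over
$$
Q(t,r):=(t-r,t+r)\times(-\kappa r,\kappa r)\,.
$$
By (iii) we can choose positive $\rho_m\to0$ such that $E'_m:=\{t\in E_m:A_m(t,\rho_m)\ge\delta\}$ satisfies $|E_m\setminus E'_m|\to0$. The set
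$$
\mathcal B_m:=\bigl\{(t,r)\in[-\tfrac12,\tfrac32]\times[\rho_m,\tfrac14]:\ A_m(t,r)\ge\delta\bigr\}
$$
is compact. Define
$$
r_m(t):=\max\Bigl(\{\rho_m\}\cup\bigl\{r'-\tfrac12|t-t'|:(t',r')\in\mathcal B_m\bigr\}\Bigr)\,.
$$
This function is $\frac12$-Lipschitz, and $\sup r_m\to0$ by (i). From now on $m$ is large.

Put $t_0=-\frac14$, $\ell_k=r_m(t_k)$ and $t_{k+1}=t_k+\ell_k$ for $k=0,\dots,K$, where $t_K<\frac54\le t_{K+1}$. (All of these depend on $m$.) Then $\frac12\ell_k\le\ell_{k+1}\le\frac32\ell_k$. Set
$$
I_k:=(t_k,t_{k+1})\,,\qquad R_k:=I_k\times(-3\kappa\ell_k,3\kappa\ell_k)\,,\qquad
\omega_m:=\sum_{k=0}^K\frac{\one_{R_k}}{6\kappa\ell_k}\,dt\,dy\,,
$$
so that $\omega_m(R_k)=\ell_k$. Since $3\ell_k>r_m(t_k)$, we have $A_m(t_k,3\ell_k)<\delta$. As $R_k$ is one sixth of $Q(t_k,3\ell_k)$,
\begin{equation}\label{near}
\int_{R_k}d(w^m)\,d\omega_m\le6\delta\ell_k\,.
\end{equation}
Along a further subsequence, the images of $\omega_m$ under $w^m$ converge weakly to a finite measure $\nu$ on $W$.

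The measure $\nu$ controls $|E_m|$. Indeed, let $t\in E'_m$. Then $(t,\rho_m)\in\mathcal B_m$, so $r_m(t)=r'-\frac12|t-t'|$ for some $(t',r')\in\mathcal B_m$. It follows that $|t-t'|<2r'$ and, by the Lipschitz bound, that $r_m(t')=r'$. Every $I_k$ which meets $(t'-r',t'+r')$ then has $r'/3\le\ell_k\le3r'$. Hence the density of $\omega_m$ is at least $1/(18\kappa r')$ a.e.~in $Q(t',r')$. Since $A_m(t',r')\ge\delta$,
$$
\int_{Q(t',r')}\bigl(d(w^m)-\delta/2\bigr)_+\,d\omega_m\ge\frac{\delta r'}9\,.
$$
The intervals $(t'-2r',t'+2r')$ cover $E'_m$. By Vitali's covering lemma they contain a disjoint subfamily with $|E'_m|\le20\sum r'$. Therefore
\begin{equation}\label{cover}
\lim_{m\to\infty}|E_m|\le\frac{180}{\delta}\int(d-\delta/2)_+\,d\nu\,.
\end{equation}

On the other hand, let us sum \eqref{line-box} over $J=I_k$, with $h=3\kappa\ell_k$. By \eqref{line-weak}, and since $\sum\ell_k\to\frac32$,
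\begin{equation}\label{barycentre}
\Bigl|\int\bigl(f_P-f_P(v)\bigr)\,d\nu\Bigr|\le9\kappa\|\eta\|_\infty\,.
\end{equation}
This holds for $P\in\FF$, and so by density for all entropy pairs.
\smallskip

\noindent\textbf{III.} We show that $\nu$ is concentrated on $L$. Fix $j\ne i$ and $v_j<b<b_j$. We prove that $\nu(\{w_j\ge b\})=0$; the values below $v_j$ are treated in the same way, with $P^+$ and $P^-$ exchanged. We may assume $\varsigma_j=1$, since the reflection $y\mapsto-y$ changes the signs of all fluxes and preserves the boxes.

Let $\tau>0$. The interval $(v_j,b)$ contains infinitely many disjoint closed intervals with rational endpoints. So we can choose rational $\xi,\eps$ with $[\xi-\eps,\xi+\eps]\subset(v_j,b)$ and $\nu(G)<\tau$. Here $P=P^++P^-$ and $G$ are as in \eqref{PG}. In this step $C$ denotes constants independent of $m$, $\tau$, $\xi$ and $\eps$. Put
$$
e_k:=C_0\,\omega_m\bigl(R_k\cap\{w^m\in G\}\bigr)+M\int_{I_k}|s_m-s|\,dt+|\mu^m_P|\bigl(I_k\times(-1,1)\bigr)\,.
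$$
As $G$ is closed, $\limsup_m\sum_ke_k\le C_0\tau$. If $e_k\le c\ell_k/8$, then \eqref{line-box}, \eqref{sign}, \eqref{small} and \eqref{near} give
\begin{equation}\label{almost-monotone}
\int_Jf_P^m(t,0)\,dt\ge2c|J|-\frac c4\,\ell_k\qquad\text{for every interval }J\subseteq I_k\,.
\end{equation}

Let $\mu^m:=|\mu^m_{P^+}|+|\mu^m_{P^-}|$ and $I_k^*:=(t_{k-1},t_{k+2})$. Call an index $k$ \emph{regular} if $0<k<K$, if $e_l\le c\ell_l/8$ for $l=k-1,k,k+1$, and if
$$
\mu^m\bigl(I_k^*\times(-1,1)\bigr)\le\mu^m(O)^{1/2}\,\ell_k\,.
$$
Neighbouring lengths are comparable, and each point lies in at most three intervals $I_k^*$. Hence
\begin{equation}\label{irregular}
\limsup_{m\to\infty}\sum_{k\text{ not regular}}\ell_k\le C\tau\,.
\end{equation}

We claim that, uniformly over regular $k$, as $m\to\infty$,
\begin{equation}\label{one-way}
\frac1{\ell_k^2}\int_{R_k}\eta^+(w^m)\,dt\,dy\le\frac1{\ell_k}\int_{I_k^*}f^m_{P^+}(t,0)\,dt+o(1)\,.
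\end{equation}
It is enough to verify this along a subsequence of an arbitrary sequence of regular indices $k=k_m$. Move $(t_k,0)$ to the origin and dilate by $1/\ell_k$. Then $R_k$ becomes $R:=(0,1)\times(-3\kappa,3\kappa)$. Along a subsequence, $I_k^*$ converges to an interval $(\tau_-,\tau_+)$ with $\tau_-\le-\frac12$ and $\tau_+\ge\frac32$. Since $\ell_k\to0$, we may also assume that the rescaled fields $(\eta^\pm(w^m),f^m_{P^\pm})$ converge weakly-$\star$ on bounded subsets of the strip $(\tau_-,\tau_+)\times\R$.

By regularity, their divergences tend to zero locally in total variation. So the limits have the form $(\pa_y\phi^\pm,-\pa_t\phi^\pm)$ with Lipschitz $\phi^\pm$. Before the limit, $|f^m_{P^\pm}|\le\Lambda\eta^\pm(w^m)$ for a fixed $\Lambda$, and at each point one of the two fields vanishes. By the div--curl lemma, $\phi^\pm$ satisfy the assumptions of Lemma \ref{lm:order}. Moreover, by the rescaled form of \eqref{line-box}, the integral of the rescaled $f^m_{P^\pm}$ over a segment $(t',t'')\times\{0\}$ converges to $\phi^\pm(t',0)-\phi^\pm(t'',0)$.

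Let $\phi=\phi^++\phi^-$. Apply \eqref{almost-monotone} to a whole neighbouring interval and to a part of $I_k$. For $t\in[0,1]$ this gives
$$
\phi(\tau_-,0)-\phi(t,0)\ge\tfrac58c\,,\qquad\phi(t,0)-\phi(\tau_+,0)\ge\tfrac58c\,.
$$
Since $0\le\pa_y\phi\le M$ and $3\kappa M<c/2$, we have $\phi(\tau_+,0)<\phi<\phi(\tau_-,0)$ on the closure of $R$. By Lemma \ref{lm:order}, $\phi^+(\tau_+,0)\le\phi^+\le\phi^+(\tau_-,0)$ there. Thus
$$
\int_R\pa_y\phi^+\,dt\,dy\le\phi^+(\tau_-,0)-\phi^+(\tau_+,0)\,.
$$
The two sides are the limits of the two integral terms in \eqref{one-way}, which proves the claim.

Multiply \eqref{one-way} by $\ell_k$ and sum over regular $k$. The remaining indices can be added to both sides with an error $C\tau+o(1)$, by \eqref{irregular} and because $M$ does not depend on $\xi$ or $\eps$. We get
$$
6\kappa\int\eta^+(w^m)\,d\omega_m\le\sum_{k=1}^{K-1}\int_{I_k^*}f^m_{P^+}(t,0)\,dt+C\tau+o(1)\,.
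$$
The sum on the right equals the sum of the integrals over $(t_0,t_{K-1})$, $(t_1,t_K)$ and $(t_2,t_{K+1})$. Each of them tends to zero by \eqref{line-weak}, since $v_j<\xi$ implies $f_{P^+}(v)=0$. As $\eta^+\ge1$ on $\{w_j\ge b\}$, we conclude that $6\kappa\,\nu(\{w_j\ge b\})\le C\tau$. The number $\tau$ is arbitrary and $\nu$ does not depend on it, so $\nu(\{w_j\ge b\})=0$.
\smallskip

\noindent\textbf{IV.} By Lemma \ref{lm:onesided} there is a pair $P_*=(\eta_*,q_*)$ with $\pa_i\eta_*=(\lambda_i-s)(w_i-v_i)$ on $L$. Integrating along $L$ we have
$$
f_{P_*}(w)-f_{P_*}(v)=\int_{v_i}^{w_i}(\lambda_i-s)^2(\zeta-v_i)\,d\zeta\,,\qquad w\in L\cap W\,.
$$
This function is non-negative and vanishes exactly on $S$. By compactness,
$$
(d-\delta/2)_+\le C'_\delta\bigl(f_{P_*}-f_{P_*}(v)\bigr)\qquad\text{on }L\cap W\,.
$$
Neither $P_*$ nor $C'_\delta$ depends on $\kappa$. Step III, \eqref{cover} and \eqref{barycentre} now give \eqref{goal}.
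\end{proof}

\begin{proof}[Proof of Theorem \ref{main-curves}]
At $z=(t,\gamma(t))$ the inner normal is a positive multiple of $(-\dot\gamma(t),1)$. Put
$$
w_\gamma(t):=(\alpha_1(z),\dots,\alpha_n(z))\,,\qquad S(t):=[w_\gamma(t)]_{\dot\gamma(t)}\,.
$$
By Theorem \ref{averaged}, $S_z\subseteq S(t)$ for a.e.~$t$.

Let $\tilde w(t,y):=w(t,\gamma(t)+y)$. This change of variables is bi-Lipschitz and preserves area, and $\pa_t\eta(\tilde w)+\pa_y\bigl(q(\tilde w)-\dot\gamma\eta(\tilde w)\bigr)$ is the image of $\mu_P$. Let $Y\subseteq(0,1)$ be the set of $y$ such that $(t,y)$ is a Lebesgue point of $\tilde w$ for a.e.~$t$. It has full measure. Take any sequence $y_m\to0$ in $Y$. For a.e.~$t_0\in(0,T)$, the functions
$$
w^m(t,y):=\tilde w\bigl(t_0+y_mt,\,y_m(1+y)\bigr)\,,\qquad s_m(t):=\dot\gamma(t_0+y_mt)
$$
satisfy the assumptions of Lemma \ref{lm:line} with $s=\dot\gamma(t_0)$ and $S=S(t_0)$. Indeed, $s_m\to s$ if $t_0$ is a Lebesgue point of $\dot\gamma$, (i) follows from \eqref{mean}, (ii) from Lemma \ref{lm:weak}(i), and (iii) from $y_m\in Y$. By that lemma and dominated convergence,
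\begin{equation}\label{almost}
\int_0^1\!\!\int_0^{T-y_m}\dist\bigl(\tilde w(t_0+y_mt,y_m),S(t_0)\bigr)\,dt_0\,dt\to0\,.
\end{equation}

The map $(v,s)\mapsto[v]_s$ has closed graph. Hence $t_0\mapsto\dist(\cdot,S(t_0))$ is a bounded measurable function with values in $C(W)$. By continuity of translations in $L^1(0,T;C(W))$, we may replace $S(t_0)$ by $S(t_0+y_mt)$ in \eqref{almost}. A shift of $t_0$ then gives
$$
\int_0^T\dist\bigl(\tilde w(t,y_m),S(t)\bigr)\,dt\to0\,,
$$
which is \eqref{trace-curve}. The last assertion follows because $q-s\eta$ is Lipschitz on $W$, uniformly for bounded $s$, and constant on each class $[v]_s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Quasi-solutions are preserved by translations and by the map $(t,x)\mapsto(-t,-x)$. In (ii) all contact classes are points, so the claim is Theorem \ref{main-curves} applied on each side of the curve.

For (i), take the representative of the bounded weak solution $u$ which is weakly-$\star$ continuous on $[0,\infty)$. By Theorem \ref{main-initial}, its one-sided essential limits at any $t_0$ exist in $L^1_{loc}$, and they must equal $u(t_0,\cdot)$. Thus, given $R$ and $\eps$, we have $\|u(t,\cdot)-u(t_0,\cdot)\|_{L^1(-R,R)}\le\eps$ for a.e.~$t$ near $t_0$. By weak lower semicontinuity of the norm, this holds for all $t$ near $t_0$.
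\end{proof}

\section{Non-existence of traces for a $3\times3$ system -- proof of Theorem \ref{counter}}

The characteristic speeds of \eqref{3x3} are $-1$, $0$ and $1$. The construction uses the resonant interaction of two families, which Joly, M\'etivier and Rauch \cite{JMR} used to amplify the total variation. Here the two waves are slightly out of resonance, so that their effect is confined to the region where they meet.

For $\ph,\psi\in C_c^\infty(\R)$, a smooth solution of \eqref{3x3} is given by
$$
u_1=\ph(x-t)\,,\quad u_2=\psi(x+t)\,,\quad u_3=\mathcal V(\ph,\psi):=\int_t^\infty\pa_x\bigl(\ph(x-s)\psi(x+s)\bigr)\,ds\,.
$$
The integrand equals both $\pa_s(\ph\psi)+2\ph'\psi$ and $-\pa_s(\ph\psi)+2\ph\psi'$. Hence the bilinear map $\mathcal V$ satisfies
\begin{equation}\label{bilinear}
\|\mathcal V(\ph,\psi)\|_\infty\le3\min\bigl\{\|\ph'\|_{L^1}\|\psi\|_\infty,\ \|\ph\|_\infty\|\psi'\|_{L^1}\bigr\}\,.
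\end{equation}

Let $(t_m,x_m)$, $m\in\N$, be an enumeration of the points $(4^{-l},j4^{-l})$ with $l\in\N$ and $0\le j\le4^l$, and put $\rho_m=t_m/2$. Take $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Set
$$
\chi_m^\pm(y):=\chi\Bigl(\frac{y-(x_m\pm t_m)}{\rho_m}\Bigr)\,,\qquad G_m(t,x):=\chi_m^-(x-t)\,\chi_m^+(x+t)\,.
$$
The function $G_m$ is supported in the square $|t-t_m|+|x-x_m|<\rho_m$. These squares are disjoint and form a locally finite family in $\{t>0\}$. For $\eps,k>0$ and $k'=(1+\eps^2)k$, let
$$
\ph_m(y):=\eps\chi_m^-(y)\cos(ky)\,,\qquad\psi_m(y):=\eps\chi_m^+(y)\cos(k'y)\,.
$$
Then $\ph_m(x-t)\psi_m(x+t)=\frac12\eps^2G_m(\cos\theta_m+\cos\tilde\theta_m)$, where
$$
\theta_m=(k'+k)x+(k'-k)t\,,\qquad\tilde\theta_m=(k'-k)x+(k'+k)t\,.
$$
For either of these phases $\theta$, the ratio $a=\pa_x\theta/\pa_t\theta$ does not depend on $k$, and
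$$
\pa_x(G_m\cos\theta)=a\,\pa_t(G_m\cos\theta)+(\pa_xG_m-a\,\pa_tG_m)\cos\theta\,.
$$
Integrate in time. For fixed $m$ and $\eps$, the last term contributes $O(1/k)$, by an integration by parts. The two values of $a$ are $(2+\eps^2)/\eps^2$ and its reciprocal, so for $\eps\le1$
\begin{equation}\label{self}
\|\mathcal V(\ph_m,\psi_m)+G_m\cos\theta_m\|_\infty\le\eps^2+C_{m,\eps}/k\,.
\end{equation}

Let $u^m$ be the smooth solution generated by $\sum_{l\le m}\ph_l$ and $\sum_{l\le m}\psi_l$, and $u^0=0$. We choose the parameters inductively. By \eqref{bilinear}, the interactions of $\ph_m$ and $\psi_m$ with the waves already chosen are $O(\eps)$, uniformly in $k$. Thus we can choose first $\eps=\eps_m\le2^{-m}$ and then, by \eqref{self}, $k=k_m\ge10/\rho_m$ so that
$$
\|u_3^m-u_3^{m-1}+G_m\cos\theta_m\|_\infty\le2^{-m}\,.
$$
The solutions $u^m$ are uniformly bounded and converge locally uniformly in $\{t>0\}$. Their limit $u$ is therefore a bounded continuous weak solution which conserves all $C^1$ entropies. Moreover,
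$$
u_3=g-\sum_mG_m\cos\theta_m\,,
$$
where $g$ is continuous on all of $\R^2$. The sum vanishes for $\frac38\,4^{-l}<t<\frac12\,4^{-l}$. For $|t-4^{-l}|<\frac18\,4^{-l}$, each $G_m(t,\cdot)$ with $t_m=4^{-l}$ equals one on an interval of length $\rho_m/2$, which contains a full period of $\cos\theta_m$. At these times the $L^1(-1,2)$ norm of the sum is bounded below independently of $l$. Hence $u_3(t,\cdot)$ has no essential limit in $L^1_{loc}$ as $t\to0$.\qed

\section{Concluding remarks}

We finish with three comments on the scope of the results.

\begin{itemize}
\item[1.] In the proof of Theorem \ref{main-initial}, the conservation form served only to ensure the integrability of \eqref{darboux}, which is automatic for $n=2$. For $2\times2$ systems the theorem therefore holds when the solution takes values in any compact set near which the system is strictly hyperbolic and the Riemann invariants are coordinates. It suffices to extend $\lambda_1<\lambda_2$ smoothly to a box. This covers isentropic gas dynamics away from vacuum for every smooth pressure with $p'>0$.

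\item[2.] The uniqueness theory of \cite{CKV} requires a stronger kind of trace, with the supremum over $y$ inside the time integral (see also \cite{Krupa}). We do not obtain that property.

\item[3.] All smooth entropies of \eqref{3x3} are affine in $u_3$. So Theorem \ref{counter} shows that the coordinate system of Riemann invariants cannot be dropped from Theorem \ref{main-initial}, but it says nothing about systems which are not rich and have a strictly convex entropy.
\end{itemize}

\end{document}
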